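\documentclass[11pt,a4paper]{amsart}
\usepackage[UKenglish]{babel}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sn}{\mathbb{S}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
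\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}

\title{Existence of harmonic $\rG_2$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Riemannian metric on a closed spin $7$-manifold, outside a set of infinite codimension, is induced by infinitely many smooth $\rG_2$-structures with divergence-free torsion. No assumption of smallness, curvature or symmetry is made. For every metric without exception there are infinitely many solutions with at most finitely many singular points each, and we show that, for each member of a generic $d$-parameter family of metrics, all such solutions together have at most $d$ singular points. The main step is a transversality theorem for harmonic unit spinors, which uses the dependence of the spin connection on the metric.

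For a generic metric, it follows that the harmonic $\rG_2$-structures are nondegenerate and countably infinite, and that the torsion energy has a smooth minimiser which attracts all nearby solutions of the isometric flow.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a closed, connected, oriented $7$-manifold which admits a spin structure. Every Riemannian metric $g$ on $M$ is induced by $\rG_2$-structures $\varphi$. These are the sections of a bundle with fibre $\SO(7)/\rG_2\simeq\R P^7$, and they form the \emph{isometric class} of $g$. In the theory of harmonic geometric structures developed by Loubeau and S\'a Earp \cite{LSE}, after Wood \cite{Wood}, the preferred members of this class are the critical points of the energy
$$
E(\varphi):=\frac12\int_M|T|^2,
$$
where $T$ is the torsion of $\varphi$. They are called \emph{harmonic}, and they are the solutions of
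\begin{equation}\label{eq:H}\tag{H}
\Div T=0.
\end{equation}
Equation \eqref{eq:H} is also Grigorian's Coulomb gauge condition \cite{Gri17}, and it describes the stationary points of the \emph{isometric flow}, the negative gradient flow of $E$.

The basic question of the subject is whether an isometric class contains a harmonic structure at all. It is pointed out in \cite[\S6.3]{LSE} that one should not expect this in general, and there are good reasons for caution. The problem is supercritical, the fibre is positively curved, and seven is the first dimension in which energy-minimising maps into $\sn^7$ can be singular. We show that \eqref{eq:H} is nevertheless solvable, in infinitely many ways, for all metrics outside a very small set.

Let $\cM$ be the space of smooth metrics on $M$, with the $C^\infty$ topology. We say that a subset of $\cM$ has \emph{codimension greater than $d$} if the smooth families $(g_s)_{s\in[0,1]^d}$ which miss it form a residual subset of $C^\infty([0,1]^d,\cM)$. For $d=0$ this means that the subset is meagre. It has \emph{infinite codimension} if this holds for all $d$. Both properties are preserved by countable unions.

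\begin{theorem}\label{thm:main}
There is a subset of $\cM$ of infinite codimension, outside which every metric is induced by a sequence of smooth $\rG_2$-structures with $\Div T=0$ and $E\to\infty$.
\end{theorem}

The proof passes through singular solutions. A harmonic $\rG_2$-structure defined outside a finite set $\Sigma\subset M$ will be called \emph{conical} if
$$
|T|\leq C\dist(\cdot,\Sigma)^{-1}\quad\text{near }\Sigma .
$$
Its \emph{singular points} are those points of $\Sigma$ across which it does not extend smoothly, and we discard the others. Smooth harmonic structures count as conical, and the metric is always smooth on all of $M$. In \S\ref{sec:minmax} we establish:

\begin{theorem}\label{thm:all}
Every $g\in\cM$ is induced by conical harmonic $\rG_2$-structures $\varphi_1,\varphi_2,\dots$ with $E(\varphi_N)\to\infty$, and such that $E(\varphi_1)\leq E(\varphi)$ for every smooth $\varphi$ in the isometric class of $g$.
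\end{theorem}

Singular points do occur, eg.\ on the round sphere (Example \ref{ex:sphere}). Our main technical result, proved in \S\ref{sec:count}, is that each one costs a parameter, even when they belong to different solutions.

\begin{theorem}\label{thm:reg}
For each $d\geq0$, the set of metrics whose conical harmonic $\rG_2$-structures have, all together, more than $d$ singular points has codimension greater than $d$. Here a point is counted once for each structure which is singular at it.
\end{theorem}

Theorem \ref{thm:main} follows at once: if its conclusion fails for $g$, then Theorem \ref{thm:all} gives infinitely many distinct singular solutions, so $g$ belongs to the set of Theorem \ref{thm:reg} for every $d$. For a generic metric we obtain a more precise picture, including convergence of the flow with no smallness condition on the torsion.

\begin{theorem}\label{thm:generic}
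For $g$ in a residual subset of $\cM$, the following hold in the isometric class of $g$.
\begin{enumerate}[(i)]
\item All conical harmonic $\rG_2$-structures are smooth and nondegenerate critical points of $E$. They form a countably infinite set.
\item The infimum of $E$ is attained by a smooth structure $\varphi_1$. For all smooth initial data sufficiently $C^2$-close to $\varphi_1$, the isometric flow exists for all time and converges exponentially to $\varphi_1$.
\end{enumerate}
Moreover, for each $n$, the set of metrics induced by at least $n$ smooth harmonic $\rG_2$-structures contains an open dense subset of $\cM$.
\end{theorem}

Let us place these results in context. Apart from special torsion types and symmetric examples, the existence theorems for \eqref{eq:H} known to us require the class to contain a structure whose torsion is small, in the sense of entropy \cite[Theorem 5.15]{DGK}, of the uniform norm \cite{Gri19,FLMS}, or of a Sobolev norm \cite[Theorem 5.7]{Gri23}. The convergence theorem of \cite{LSE} assumes a bound on the torsion along the whole flow, and the flow can blow up in finite time even on a flat torus \cite{FLMS}.

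We borrow a good deal from harmonic maps and minimal submanifolds. Theorem \ref{thm:all} adapts the Ginzburg--Landau min-max method of Karpukhin and Stern \cite{KS}, with odd families as in \cite{GG} and the capacity argument of Hong and Wang \cite{HW}. Both Theorems \ref{thm:all} and \ref{thm:reg} depend on results of X.~Li \cite{Li1} about harmonic maps into spheres, recalled in Proposition \ref{prop:Li}. The principle that isolated singularities of negative Fredholm index do not persist is due to Y.~Li and Wang \cite{LW} and Carlotto, Y.~Li and Wang \cite{CLW}, extending White's bumpy metrics theorem \cite{White}. The closest earlier result is \cite{Li2}, where that principle is used to show that stable stationary harmonic maps from a $7$-dimensional domain to $\sn^k$, $k\geq7$, are smooth for generic \emph{boundary data}.

On a closed manifold only the metric can be perturbed, and this raises a new difficulty. For a harmonic map into an equator $\sn^6\subset\sn^7$, a change of domain metric moves the tension field tangentially to the equator, so it never reaches the obstructions in the normal direction. For $\rG_2$-structures the metric also enters through the spin connection, and the purpose of \S\ref{sec:indep} is to show that this is enough. We prove that, outside a set of metrics of infinite codimension, conformal perturbations reach all the obstructions of any finite collection of distinct solutions simultaneously. The argument shows that the pointwise polynomial relations among harmonic spinors and their Jacobi fields, which a priori are only $\Spin(7)$-invariant, must be invariant under the projective action of $\mathrm{SL}(8,\R)$.

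We do not know whether the exceptional set in Theorem \ref{thm:main} is empty, and we do not control the homotopy classes of the solutions; see the Afterword.

\part{Harmonic $\rG_2$-structures with conical singularities}

\section{$\rG_2$-structures as unit spinors}

\subsection{The tension field and the Jacobi operator}

We recall the spinorial description from \cite{FKMS,ACFH}. The real spinor bundle $S$ of a spin structure is Euclidean of rank $8$. Clifford multiplication by a vector $X$ is skew-symmetric, with square $-|X|^2$. A unit spinor $u$ defines a $\rG_2$-structure, and this identifies the bundle of compatible $\rG_2$-structures with the projectivisation of $S$. Twisting by a real line bundle changes the spin structure, and real line bundles extend across isolated points. Hence every compatible $\rG_2$-structure on the complement of a finite set is given by a unit spinor, unique up to sign, for one of the finitely many spin structures of $M$.

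We normalise the torsion by $\nabla_Xu=T(X)\cdot u$, which differs from other conventions by a constant factor. With $\Delta:=\tr\nabla^2$, we have $|T|=|\nabla u|$ and
$$
\tau_g(u):=\Delta u+|\nabla u|^2u=(\Div T)\cdot u .
$$
So \eqref{eq:H} reads $\tau_g(u)=0$, and the isometric flow is $\partial_tu=\tau_g(u)$, up to a rescaling of time. The linearisation of $\tau_g$ at a harmonic unit spinor is the \emph{Jacobi operator}
$$
L_uw:=\Delta w+|\nabla u|^2w+2\lan\nabla u,\nabla w\ran u .
$$
It acts on sections of $u^\perp$, where it is elliptic and formally self-adjoint. Its solutions in $u^\perp$ are the \emph{Jacobi fields}, and a smooth $u$ is \emph{nondegenerate} if it has none except zero.

\subsection{Variation of the metric}\label{sec:metric}

Fix a reference metric $\bar g$. For $g\in\cM$, the positive $\bar g$-symmetric endomorphism which takes $\bar g$-orthonormal frames to $g$-orthonormal frames identifies the spinor bundles of $g$ with those of $\bar g$. Thus $\tau_g$ acts on a fixed bundle, with coefficients depending smoothly on the $2$-jet of $g$.

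Let $g_t$ be a path of metrics with derivative $h$ at $t=0$. If orthonormal frames are moved with velocity $\dot e_i=-\frac12h(e_i)$, the derivative of the spin connection is \cite{BG}, \cite[\S4]{AWW}
\begin{equation}\label{eq:BG}
\omega_X(h)=\frac14\sum_{a\neq b}(\nabla_{e_a}h)(X,e_b)\,e_a\cdot e_b .
\end{equation}
Our fixed identification differs from this one by an infinitesimal rotation, which depends pointwise and linearly on $h$, and vanishes when $h$ is a multiple of $g$.

\begin{lemma}\label{lem:conf}
Let $u$ be a harmonic unit spinor on an open set $U$, let $w$ be a smooth section of $u^\perp$, and let $f\in C_c^\infty(U)$. Denoting the Dirac operator by $D$,
$$
\int_U\Big\lan\frac{d}{dt}\Big|_{t=0}\tau_{e^{2tf}g}(u),w\Big\ran=-\int_Uf\,B(u,w),
\qquad B(u,w):=6\lan\nabla u,\nabla w\ran-\lan Du,Dw\ran .
$$
\end{lemma}

\begin{proof}
We may cut $w$ off away from the support of $f$. For $g_t=e^{2tf}g$, with spin connection $\nabla^t$,
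$$
-\int\lan\tau_{g_t}(u),w\ran\,d\!\vol_{g_t}=\int e^{5tf}\lan\nabla^tu,\nabla^tw\ran_g\,d\!\vol_g .
$$
By \eqref{eq:BG}, the derivative of $\nabla^t_X$ is $-\frac12(X\cdot\nabla f+X(f))$. Since $\lan u,w\ran=0$, the right-hand side has derivative
$$
\int5f\lan\nabla u,\nabla w\ran+\tfrac12\lan\nabla f\cdot u,Dw\ran+\tfrac12\lan\nabla f\cdot w,Du\ran .
$$
Now $\int\lan\nabla f\cdot u,Dw\ran=\int f(\lan u,D^2w\ran-\lan Du,Dw\ran)$, and similarly with $u$ and $w$ exchanged. Finally, the Lichnerowicz formula and $\Delta\lan u,w\ran=0$ give $\lan u,D^2w\ran+\lan w,D^2u\ran=2\lan\nabla u,\nabla w\ran$.
\end{proof}

\subsection{Conical singularities}\label{sec:cones}

\begin{example}\label{ex:sphere}
Write the round metric of $\sn^7$ as $e^{2f}g_{\R^7}$, with $e^f=2/(1+|x|^2)$, and let $u$ be a constant unit spinor in this chart. Then $\nabla_{\partial_i}u=A_iu$, with $A_i=\frac12\sum_{a\neq i}(\partial_af)\,e_a\cdot e_i$. Since $\sum_i\partial_i(e^{5f}A_i)=0$ and $\sum_iA_i^2$ is a scalar, $u$ is harmonic. Its torsion has norm $\frac{\sqrt6}{2}\cot\frac r2$, where $r$ is the distance to the pole, so it is conical with one singular point. The pole is arbitrary, so the round metric has infinitely many singular solutions.
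\end{example}

Singularities are modelled on harmonic maps into $\sn^7$. Recall that a weakly harmonic map $v$ from a Euclidean domain to $\sn^7$ is \emph{stationary} if its stress-energy tensor is weakly divergence-free. It is \emph{stable} if $\int|\nabla X|^2-|\nabla v|^2|X|^2\geq0$ for all compactly supported $X\in H^1\cap L^\infty$ with $X\perp v$. We use the following results of X.~Li.

\begin{proposition}[{\cite[Theorems 1.1 and 1.3]{Li1}}]\label{prop:Li}
\quad
\begin{enumerate}[(i)]
\item A stable stationary harmonic map from a domain of $\R^7$ to $\sn^7$ is smooth outside a closed set of Hausdorff dimension zero.
\item Every nonconstant smooth harmonic map $v:\sn^6\to\sn^7$ has Morse index $\Ind(v)\geq8$.
\end{enumerate}
\end{proposition}

The next lemma is Simon's theorem on uniqueness of tangent maps \cite{Simon}. We include the argument because the connection introduces extra terms.

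\begin{lemma}\label{lem:tangent}
Let $p$ be a singular point of a conical harmonic unit spinor $u$. In normal coordinates and a smooth orthonormal frame of $S$ around $p$, the maps $u(r\,\cdot)$ converge in $C^\infty_{\rm loc}(\R^7\setminus\{0\})$, as $r\to0$, to $v_p(x/|x|)$, where $v_p:\sn^6\to\sn^7$ is a nonconstant smooth harmonic map.
\end{lemma}

\begin{proof}
Put $U(t,\theta):=u(e^{-t}\theta)$. By the conical bound and interior estimates, all derivatives of $U$ are bounded, and
$$
U_{tt}-5U_t+\Delta_{\sn^6}U+(|U_t|^2+|\nabla_\theta U|^2)U=O(e^{-t}),
$$
where the derivatives of the error are also $O(e^{-t})$. Let $\cE$ be the Dirichlet energy and $\|\cdot\|$ the $L^2$-norm on $\sn^6$. The bounded function $\cE(U)-\frac12\|U_t\|^2$ has derivative $-5\|U_t\|^2+O(e^{-t})$. Hence
$$
K(t):=e^{-t}+\int_t^\infty\|U_t\|^2
$$
is finite, and $U_t\to0$ with all derivatives. Let $v$ be a subsequential limit of $U(t)$. It is harmonic, and $K(t)\leq|\cE(U(t))-\cE(v)|+Ce^{-t}$.

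Set $\beta(t):=(K(t-1)-K(t+1))^{1/2}\geq e^{-t/2}$. Interior estimates for the differentiated equation give $\|U_t\|+\|U_{tt}\|\leq C\beta$, so the tension field of $U(t):\sn^6\to\sn^7$ has norm at most $C\beta(t)$. By the \L ojasiewicz--Simon inequality \cite{Simon}, there is $\vartheta\in\,]0,\frac12]$ such that $|\cE-\cE(v)|^{1-\vartheta}$ is bounded by a multiple of that norm, on a $C^3$-neighbourhood of $v$. While $U(t)$ lies in this neighbourhood, and $t$ is large, we therefore have $K(t-1)^{1-\vartheta}\leq C\beta(t)$, and so
$$
\|U_t\|\leq C\beta(t)\leq C\frac{K(t-1)-K(t+1)}{K(t-1)^{1-\vartheta}}\leq C\big(K(t-1)^\vartheta-K(t+1)^\vartheta\big).
$$
The $L^2$-length of $U$ on any such interval $[t_1,t_2]$ is thus at most $CK(t_1-1)^\vartheta$. Take $t_1$ large with $U(t_1)$ close to $v$. By interpolation, $U$ never leaves the neighbourhood, and it converges to $v$.

If $v$ were constant, $u$ would be a continuous $H^1$ weak solution of $\tau_g(u)=0$ across $p$, hence smooth there.
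\end{proof}

Let $\Sigma$ be the singular set of $u$, and let $r>0$ be a smooth function on $M\setminus\Sigma$ which equals the distance to $\Sigma$ near $\Sigma$. Define weighted Sobolev spaces by
$$
\|w\|_{H^k_\delta}^2:=\sum_{j\leq k}\int_Mr^{2(j-\delta)-7}|\nabla^jw|^2 .
$$
The following computation is parallel to those in \cite{CLW,Li2}.

\begin{lemma}\label{lem:index}
For all $\delta<0$ close enough to $0$, the operator $L_u:H^2_\delta(u^\perp)\to H^0_{\delta-2}(u^\perp)$ is Fredholm, of index
$$
-\sum_{p\in\Sigma}\Ind(v_p)\leq-8\,\#\Sigma .
$$
\end{lemma}

\begin{proof}
Near $p$, identify $u^\perp$ with $v_p^\perp$ by orthogonal projection. By Lemma \ref{lem:tangent}, the operator $r^2L_u$ is asymptotic to $(r\partial_r)^2+5r\partial_r+L_{v_p}$, where $L_{v_p}$ is the Jacobi operator of $v_p$. Each eigenvalue $\mu$ of $-L_{v_p}$ gives two indicial roots, the solutions of $\gamma(\gamma+5)=\mu$. By \cite{LM}, $L_u$ is Fredholm when $\delta$ is not the real part of a root, and its index $\ind(\delta)$ increases, as $\delta$ decreases, by the number of roots crossed, with multiplicity.

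Choose $\delta\in\,]-1,0[$ such that no eigenvalue lies in $[\delta(\delta+5),0[$. The roots with real part in $[-5-\delta,\delta]$ are then precisely those with $\mu<0$, and none lies at an endpoint. So $\ind(-5-\delta)-\ind(\delta)=2\sum_p\Ind(v_p)$. The dual of $H^0_{\delta-2}$ is $H^0_{-5-\delta}$, so self-adjointness and elliptic regularity give $\ind(-5-\delta)=-\ind(\delta)$. We conclude by Proposition \ref{prop:Li}--(ii).
\end{proof}

\section{The min-max construction}\label{sec:minmax}

In this section we fix an arbitrary metric and a spin structure, and prove Theorem \ref{thm:all}.

\subsection{Critical levels of the relaxed energy}

Let $W$ be a smooth radial function on $\R^8$ which equals $\frac14(1-|u|^2)^2$ for $|u|\leq2$, has positive radial derivative for $|u|>1$, and equals $|u|^2$ for large $|u|$. On $H^1(S)$, set
$$
E_\eps(u):=\int_Me(u),\qquad e(u):=\tfrac12|\nabla u|^2+\eps^{-2}W(u).
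$$
This functional is even, coercive and $C^2$. It satisfies the Palais--Smale condition, and its Hessian is a compact perturbation of the identity. By the maximum principle and elliptic regularity, its critical points are smooth solutions of
\begin{equation}\label{eq:GL}
\Delta u+\lambda u=0,\qquad\lambda:=\eps^{-2}(1-\rho),\qquad\rho:=|u|^2\leq1 .
\end{equation}
For $N\geq1$, define
$$
c_N(\eps):=\inf\big\{\max E_\eps\circ\gamma\;\big|\;\gamma:\sn^{N-1}\to H^1(S)\text{ continuous and odd}\big\}.
$$
Let $\Lambda_1\leq\Lambda_2\leq\dots$ be the eigenvalues of $-\Delta$ on $S$.

\begin{lemma}\label{lem:levels}
For each $N$, we have $\sup_\eps c_N(\eps)<\infty$ and $\liminf_{\eps\to0}c_N(\eps)\geq\frac12\Lambda_N\vol(M)$.
\end{lemma}

\begin{proof}
The bundle $S$ has a unit section $s$, and $M$ has two orthonormal vector fields $X_1,X_2$, by a theorem of Thomas, cf.\ \cite[\S3]{FKMS}. Through the orthonormal sections $s$, $X_1\cdot s$, $X_2\cdot s$, we regard maps $M\to\R^3$ as spinors.

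Identify $M$ with a polyhedron by a bi-Lipschitz triangulation, and $\sn^{N-1}$ radially with the boundary of the cross-polytope. Take the barycentric subdivision of the product cell complex $\sn^{N-1}\times M$. It is invariant under $(y,x)\mapsto(-y,x)$, and no simplex contains two opposite vertices. Choose values in $\R^3$ at the vertices, oddly, and extend them affinely on simplices to a map $f$. On each top-dimensional simplex $\sigma$,
$$
f(y,x)=A_\sigma x+b_\sigma(y),\qquad A_\sigma:\R^7\to\R^3\text{ linear}.
$$
For almost every choice of the values, all the $A_\sigma$ are surjective. As $|z|^{-2}$ is locally integrable on $\R^3$, it follows that $\int_M|f(y,\cdot)|^{-2}$ is bounded independently of $y$.

The spinors $u_y:=f(y,\cdot)/\max\{|f(y,\cdot)|,\eps\}$ are odd in $y$ and satisfy $e(u_y)\leq C(1+|f|^{-2})$. Hence $E_\eps(u_y)$ is bounded independently of $y$ and $\eps$. The family is continuous in $L^2$, so $y\mapsto e^{t\Delta}u_y$ is continuous in $H^1$ for $t>0$. This smoothing does not increase the Dirichlet term, and it changes the potential term by $o(1)$ as $t\to0$, uniformly in $y$. This proves the upper bound.

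By the Borsuk--Ulam theorem, every odd family contains a spinor $u$ orthogonal to the first $N-1$ eigenspinors, and then $E_\eps(u)\geq\frac12\Lambda_N\int|u|^2$. A bound on $E_\eps(u)$ gives $\int|u|^2\geq\vol(M)-C\eps$.
\end{proof}

For small $\eps$ we have $c_N(\eps)<E_\eps(0)$, so the involution $u\mapsto-u$ acts freely near this level. The equivariant min-max theorem with Morse index bounds \cite{LS}, \cite[Chapter 10]{Gho} then gives a critical point $u_\eps$ with
\begin{equation}\label{eq:crit}
E_\eps(u_\eps)=c_N(\eps)\quad\text{and Morse index at most }N.
\end{equation}

\subsection{A priori estimates}

The first two estimates below are the analogues of those in \cite{CS}, and the third of those in \cite{HW,KS}. We call $u$ \emph{stable} on an open set if the second variation is nonnegative on sections compactly supported there.

\begin{lemma}\label{lem:est}
There are $r_0,\eta,C>0$, depending only on $(M,g)$, such that every solution of \eqref{eq:GL} has the following properties, for $x\in M$ and $0<s<r\leq r_0$.
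\begin{enumerate}[(i)]
\item With $\Theta(x,r):=e^{Cr}r^{-5}\int_{B_r(x)}(1+e(u))$, and $\nabla_{\rm rad}$ the radial derivative,
$$
\Theta(x,r)-\Theta(x,s)\geq\int_{B_r(x)\setminus B_s(x)}\dist(\cdot,x)^{-5}|\nabla_{\rm rad}u|^2 .
$$
\item If $\int_{B_r(x)}e(u)<\eta r^5$, then $e(u)\leq Cr^{-2}$ on $B_{r/4}(x)$.
\item If $u$ is stable on an open set $U\subset B_{r_0}(x)$, then $\int\chi^2e(u)\leq C\|\chi\|_{H^1}^2$ for all $\chi\in C_c^\infty(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:GL} and the Ricci identity, for every vector field $X$,
\begin{equation}\label{eq:stress}
\big|\Div\big(e(u)g-\lan\nabla_\bullet u,\nabla_\bullet u\ran\big)(X)\big|\leq C|\mathrm{Rm}|\,|\nabla u|\,|X|.
\end{equation}
Integrating against the gradient of $\frac12\dist(\cdot,x)^2$ over $B_r(x)$, we get
$$
r\int_{\partial B_r}e(u)\geq5\int_{B_r}e(u)+r\int_{\partial B_r}|\nabla_{\rm rad}u|^2-Cr\int_{B_r}(1+e(u)),
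$$
and the claim follows by integration in $r$.

(ii) The Bochner formula gives $\Delta e(u)\geq\lambda^2\rho-2\lambda|\nabla u|^2-C(1+e(u))$. Where $\rho\geq\frac12$, the first two terms add up to at least $-2|\nabla u|^4$. Elsewhere $\lambda\leq8e(u)$. Thus $f:=1+e(u)$ satisfies $\Delta f\geq-Cf^2$. Following Schoen's argument \cite{Schoen}, let $y$ maximise $(\frac r2-\dist(x,\cdot))^2f$ on $B_{r/2}(x)$. If the maximum exceeds $4$, then $f\leq4f(y)$ on the ball of radius $s=f(y)^{-1/2}$ about $y$. The mean value inequality and (i) give $1\leq C\Theta(y,s)\leq C(\eta+r_0^2)$, which is false for small $\eta$ and $r_0$.

(iii) The second variation is
$$
Q(w)=\int|\nabla w|^2-\lambda|w|^2+2\eps^{-2}\lan u,w\ran^2 .
$$
Take a local orthonormal frame $s_1,\dots,s_8$ of $S$, and $w_a:=\chi(s_a-\lan s_a,u\ran u)$. Put $\zeta:=|\chi|+|\nabla\chi|$, and let $\mathcal R$ stand for terms bounded by $C\int(\zeta^2+\zeta|\chi||\nabla u|)$. Then
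$$
0\leq\sum_aQ(w_a)=\int\chi^2\Big(2\rho|\nabla u|^2+\tfrac12|\nabla\rho|^2-\lambda(8-2\rho+\rho^2)+2\lambda\rho(1-\rho)\Big)+\mathcal R .
$$
Testing \eqref{eq:GL} with $\chi^2\rho u$ gives $\int\chi^2(\rho|\nabla u|^2+\frac12|\nabla\rho|^2)=\int\chi^2\lambda\rho^2+\mathcal R$. Therefore
$$
0\leq\int\chi^2\lambda(4\rho-\rho^2-8)+\mathcal R\leq-5\int\chi^2\lambda+\mathcal R .
$$
Testing with $\chi^2u$ gives $\int\chi^2|\nabla u|^2\leq\int\chi^2\lambda+\mathcal R$. Since $e(u)\leq|\nabla u|^2+\lambda$, we conclude by Young's inequality.
\end{proof}

\subsection{Convergence to a conical solution}

We use the fact that a compact set of finite $5$-dimensional Hausdorff measure in a $7$-manifold has zero capacity \cite[\S4.7]{EG}. That is, there are smooth functions $0\leq\chi_k\leq1$, equal to $1$ near the set and supported in any given neighbourhood of it, which tend to zero in $H^1$ and almost everywhere.

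\begin{proposition}\label{prop:limit}
Let $u_j$ be critical points of $E_{\eps_j}$, with $\eps_j\to0$, bounded energy and Morse index at most $N$. Then a subsequence converges in $H^1$ to a conical harmonic unit spinor $u$, and $E_{\eps_j}(u_j)\to E(u)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the concentration set.} Passing to a subsequence, $u_j$ converges weakly in $H^1$ to a unit spinor $u$, and $e(u_j)\,d\!\vol$ converges to a measure $\mu$. By Lemma \ref{lem:est}--(i), $\mu$ has no atoms. The set
$$
\Sigma:=\{x\mid\mu(\bar B_r(x))\geq\eta r^5\text{ for all }r\leq r_0\}
$$
is closed, and has finite $5$-dimensional measure by the Vitali covering lemma.

On $M\setminus\Sigma$, Lemma \ref{lem:est}--(ii) bounds $e(u_j)$ locally, so $u_j\to u$ locally uniformly. Since $\int_M\lambda_j\rho_j=\int_M|\nabla u_j|^2$, the functions $\lambda_j$ are locally bounded in $L^1$ there. Testing \eqref{eq:GL} with $\chi^2(u_j-u)$ shows that $u_j\to u$ in $H^1_{\rm loc}(M\setminus\Sigma)$. On the same set, the potential term $\frac14\lambda_j(1-\rho_j)$ tends to zero in $L^1_{\rm loc}$, and the identity $\lambda_j\rho_j=|\nabla u_j|^2-\frac12\Delta\rho_j$ shows that $\lambda_j\to|\nabla u|^2$ as measures. Hence $u$ is a locally Lipschitz, and so smooth, solution of $\tau_g(u)=0$ on $M\setminus\Sigma$, where $\mu=\frac12|\nabla u|^2d\!\vol$. By zero capacity, $u$ is a weak solution on $M$.

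\emph{Step 2: strong convergence.} Every $x\in M$ has a punctured ball $B_x^*$ such that, on each concentric annulus compactly contained in $B_x^*$, infinitely many $u_j$ are stable. Otherwise we could find $N+1$ disjoint annuli on each of which all but finitely many $u_j$ are unstable, against the index bound. By Lemma \ref{lem:est}--(iii),
\begin{equation}\label{eq:cap}
\int\chi^2d\mu\leq C\|\chi\|^2_{H^1},\qquad\chi\in C_c^\infty(B_x^*).
\end{equation}
Since $\Sigma$ has zero capacity and $\mu$ has no atoms, $\mu(\Sigma)=0$. Hence $E_{\eps_j}(u_j)\to E(u)$ and $u_j\to u$ in $H^1$. Consequently Lemma \ref{lem:est}--(i),(ii) and the weak form of \eqref{eq:stress} hold for $u$, with $e(u)=\frac12|\nabla u|^2$.

Let $w$ be a smooth section of $u^\perp$ with compact support in $B_x^*\setminus\Sigma$. Its projections $w_j$ onto $u_j^\perp$ converge to $w$, uniformly and in $H^1$. Taking the limit of $Q(w_j)\geq0$ along a subsequence,
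\begin{equation}\label{eq:stab}
\int|\nabla w|^2-|\nabla u|^2|w|^2\geq0 .
\end{equation}

\emph{Step 3: blow-up.} Fix $x\in M$ and $r_j\to0$, and let $v_j(y):=u(\exp_x(r_jy))$, in a radially parallel frame. The rescaled metrics and connections converge smoothly to the flat ones, and by monotonicity the $v_j$ have locally bounded energy. Pass to a subsequence with weak limit $v:\R^7\to\sn^7$, limit energy measure $\mu'$, and concentration set $\Sigma'$ defined as in Step 1. Off $\Sigma'$, the convergence is smooth. The measure $\mu'$ has no atoms and inherits \eqref{eq:cap} on $\R^7\setminus\{0\}$, so again $\mu'(\Sigma')=0$ and $v_j\to v$ in $H^1_{\rm loc}$.

It follows that $v$ is weakly harmonic. It is stationary by \eqref{eq:stress}, since the curvature scales to zero, and it is $0$-homogeneous by Lemma \ref{lem:est}--(i). By \eqref{eq:stab} it is stable for variations supported off $\Sigma'\cup\{0\}$, hence for all bounded $H^1$ variations, after multiplying them by $1-\chi_k$. The singular set of $v$ is a cone, so Proposition \ref{prop:Li}--(i) shows that $v$ is smooth off the origin. By strong convergence and Lemma \ref{lem:est}--(ii), the gradients of the $v_j$ are uniformly bounded near the unit sphere, for large $j$.

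Every sequence $r_j\to0$ has such a subsequence. Therefore $|\nabla u|\leq C_x\dist(\cdot,x)^{-1}$ on some punctured ball about $x$, and $u$ is smooth there. Since $M$ is compact, $u$ is conical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose the spin structure for which the infimum of $E$ over unit $H^1$ spinors is least. Proposition \ref{prop:limit}, applied to \eqref{eq:crit}, gives a conical harmonic structure $\varphi_N$, with $E(\varphi_N)\geq\frac12\Lambda_N\vol(M)$ by Lemma \ref{lem:levels}. Finally $c_1(\eps)=\min E_\eps$ is at most the energy of any unit spinor, so $\varphi_1$ is minimising.
\end{proof}

\part{Smoothness in generic families of metrics}

\section{Independence of Jacobi fields}\label{sec:indep}

By Lemma \ref{lem:conf}, conformal perturbations fail to reach the obstructions of solutions $u^1,\dots,u^m$ only if there are nontrivial Jacobi fields with $\sum_\nu B(u^\nu,w^\nu)=0$. This can happen: in Example \ref{ex:sphere}, a direct computation gives $B(u,w)=0$ for every $w\perp u$. We show in this section that it is an accident of infinite codimension. The argument is local.

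\subsection{Free metrics}

Consider tuples $\Psi=(u^\nu,w^\nu)_{\nu=1}^m$ of local smooth spinors which solve
\begin{equation}\label{eq:sys}
\Delta u^\nu+|\nabla u^\nu|^2u^\nu=0,\qquad
\Delta w^\nu+|\nabla u^\nu|^2w^\nu+2\lan\nabla u^\nu,\nabla w^\nu\ran u^\nu=0 .
\end{equation}
In a spin frame at a point, $(\Psi,\nabla_1\Psi,\dots,\nabla_7\Psi)$ is an element $(z,z_1,\dots,z_7)$ of $(\R^{16m})^8$, on which we may evaluate a polynomial $F$. Let $\cA$ be the $\Spin(7)$-invariant set of tuples $A=(A_1,\dots,A_7)$ of Clifford elements of the form
$$
A_i=\xi\cdot He_i,\qquad\xi\in\R^7,\quad|\xi|=1,\quad H\text{ a symmetric matrix},\quad H\xi=0 .
$$
By \eqref{eq:BG}, these are the directions in which a rapidly oscillating, transverse change of metric moves the connection. Set
$$
\partial_AF:=\frac{d}{dt}\Big|_{t=0}F(z,z_1+tA_1z,\dots,z_7+tA_7z).
$$

\begin{definition}
A metric is \emph{free at $p$} if the following holds for every $m$, every solution $\Psi$ of \eqref{eq:sys} near $p$, and every polynomial $F$. If $F(\Psi,\nabla\Psi)=0$ near $p$ in all spin frames, then $(\partial_AF)(\Psi,\nabla\Psi)=0$ at $p$ in all spin frames, for all $A\in\cA$. We fix a countable dense subset of $M$, and call a metric \emph{free} if it is free at each point of that subset.
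\end{definition}

The proof of the next result is a count of jets, in the spirit of \cite{KM}. Solutions of \eqref{eq:sys} depend on functions of six variables, whereas one further equation involving the metric constrains a function of seven.

\begin{proposition}\label{prop:free}
The set of metrics which are not free has infinite codimension.
\end{proposition}

\begin{proof}
By countability, we may fix $p$, $m$, a bound $\ell$ on the degree of $F$, and the number $d$ of parameters. A local spin frame for $\bar g$ determines one for every $g$, as in \S\ref{sec:metric}, and we take components in this frame. If freeness fails in some frame at $p$, it fails in this one, after rotating $F$ and $A$.

Let $J^k$ be the space of $k$-jets of metrics at $p$. Let $\cP$ be the open set of triples $(j^kg,j^k\Psi,F)$, with $\deg F\leq\ell$, such that $(\partial_AF)(\Psi,\nabla\Psi)(p)\neq0$ for some $A\in\cA$. Define a smooth map $\Upsilon$ on $\cP$ with two components: the $(k-2)$-jet of the left-hand sides of \eqref{eq:sys}, and the $(k-1)$-jet of $F(\Psi,\nabla\Psi)$ without its constant term. We claim that $\Upsilon$ is a submersion.

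Fix a point of $\cP$, and coordinates $y$ centred at $p$ with $\partial_i=e_i$ at $p$. For $2\leq j\leq k$, vary $g$ and $\Psi$ by homogeneous polynomials $h$ and $V$ of degree $j$. The infinitesimal rotation mentioned after \eqref{eq:BG} is $O(|y|^j)$, and we compensate for it by rotating $\Psi$ as well. Then $\nabla_i\Psi$ varies by $Z_i+O(|y|^j)$, where
$$
Z_i:=\partial_iV+\frac14\sum_{a\neq b}(\partial_ah_{ib})\,e_a\cdot e_b\cdot\Psi(p).
$$
The two components of $\Upsilon$ therefore vary by
\begin{equation}\label{eq:lead}
\sum_i\partial_iZ_i+O(|y|^{j-1})\qquad\text{and}\qquad\sum_i\frac{\partial F}{\partial z_i}\Big|_p\,Z_i+O(|y|^j).
\end{equation}
By induction on $j$, it is enough to show that the leading terms, of degrees $j-2$ and $j-1$, can be prescribed arbitrarily. The first can be prescribed with $h=0$, since the Euclidean Laplacian is surjective on homogeneous polynomials. It remains to prescribe the second while keeping the first equal to zero.

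Choose $A_i=\xi_0\cdot He_i$ in $\cA$ with $\partial_AF\neq0$ at $p$, and put
$$
\hat H(\xi):=(|\xi|^2-\xi\xi^{T})\,H\,(|\xi|^2-\xi\xi^{T}),\qquad\text{so that}\quad\hat H(\xi)\xi=0,\quad\hat H(\xi_0)=H .
$$
Take $V=0$ and $h=\hat H(\partial)f$, with $f$ a homogeneous polynomial of degree $j+4$. Then $h$ is divergence-free, so the first leading term in \eqref{eq:lead} vanishes. The second is $q(\partial)f$, where
$$
q(\xi):=\frac14\sum_i\frac{\partial F}{\partial z_i}\Big|_p\big(\xi\cdot\hat H(\xi)e_i\cdot\Psi(p)\big).
$$
This is a homogeneous polynomial of degree five, and $q(\xi_0)=\frac14\partial_AF\neq0$. Hence $q(\partial)$ maps homogeneous polynomials of degree $j+4$ onto those of degree $j-1$, because its transpose is multiplication by $q$, which is injective. This proves the claim.

Thus $\cZ:=\Upsilon^{-1}(0)$ is a manifold. With $n_k:=\binom{k+7}{7}$,
$$
\dim\cZ-\dim J^k=16m(n_k-n_{k-2})-(n_{k-1}-1)+\dim\{F\mid\deg F\leq\ell\}=-\frac{k^7}{7!}+O(k^6).
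$$
Choose $k$ so that this is less than $-d$. A metric for which freeness fails, with the given $p,m,\ell$, has its $k$-jet in the image of the projection $\pi:\cZ\to J^k$. Given a family $(g_s)$, the map $(s,\zeta)\mapsto\pi(\zeta)-j^kg_s$ on $[0,1]^d\times\cZ$ has image of measure zero. So there are arbitrarily small smooth tensors $h$ for which the jets of $(g_s+h)$ miss $\pi(\cZ)$. Missing the image of a compact subset of $\cZ$ is an open condition, and $\cZ$ is $\sigma$-compact.
\end{proof}

\subsection{Projective invariance of the relations}

\begin{proposition}\label{prop:indep}
Let $g$ be free. On an open set $U$, let $u^1,\dots,u^m$ be harmonic unit spinors, with Jacobi fields $w^1,\dots,w^m$ such that
$$
\sum_\nu B(u^\nu,w^\nu)=0\quad\text{on }U .
$$
Then all the $w^\nu$ vanish at every point where the lines $\R u^\nu$ are pairwise distinct.
\end{proposition}

\begin{proof}
Let $\cI$ be the space of polynomials which vanish on $(\Psi,\nabla\Psi)$ at all points of $U$, in all spin frames, and let $\cI_0\subset\cI$ consist of those which depend on $z$ alone. Both spaces are $\Spin(7)$-invariant. By freeness and continuity, $\partial_A\cI\subset\cI$ for all $A\in\cA$.

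Take five distinct indices $a,b,a',b',c$. Define $A\in\cA$ by $\xi=e_a$ and $H=e_b\otimes e_c+e_c\otimes e_b$, so that its nonzero entries are $A_b=e_a\cdot e_c$ and $A_c=e_a\cdot e_b$. Define $A'$ in the same way from $a',b',c$. Then $\sum_ie_i\cdot A_i=\sum_ie_i\cdot A_i'=0$, and $c$ is the only index at which both tuples are nonzero. The elements
$$
\alpha:=A_c=e_a\cdot e_b\qquad\text{and}\qquad\alpha':=A_c'=e_{a'}\cdot e_{b'}
$$
are skew-symmetric and commute, so $\Omega:=\alpha\alpha'$ is symmetric. The $35$ products of four distinct basis vectors span the space $\mathrm{Sym}_0$ of trace-free symmetric endomorphisms of $\R^8$, and all of them arise in this way.

\emph{Step 1: a relation without derivatives.} Apply $\partial_A\partial_{A'}$ to $\sum_\nu B(u^\nu,w^\nu)\in\cI$. The Dirac terms disappear, and what remains is $6\sum_\nu(\lan\alpha u^\nu,\alpha'w^\nu\ran+\lan\alpha'u^\nu,\alpha w^\nu\ran)$. Hence
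\begin{equation}\label{eq:P}
P_\Omega(z):=\sum_\nu\lan\Omega u^\nu,w^\nu\ran\in\cI_0\qquad\text{for all }\Omega\in\mathrm{Sym}_0 .
\end{equation}

\emph{Step 2: new relations from old.} Write \eqref{eq:sys} as $\Delta\Psi=-\sum_i\Gamma_\Psi(\nabla_i\Psi,\nabla_i\Psi)$, where the symmetric bilinear map $\Gamma_z$ is given on each pair by
$$
\Gamma_{(u,w)}\big((\dot u,\dot w),(\dot u,\dot w)\big)=\big(|\dot u|^2u,\;|\dot u|^2w+2\lan\dot u,\dot w\ran u\big).
$$
Let $P\in\cI_0$. Differentiate $P(\Psi)=0$ twice along geodesics, in parallel frames, and take the trace. This shows that
$$
\sum_i\Big(P''(z)(z_i,z_i)-P'(z)\,\Gamma_z(z_i,z_i)\Big)\in\cI .
$$
Applying $\partial_A\partial_{A'}$, we find $P''(z)(\alpha z,\alpha'z)-P'(z)\Gamma_z(\alpha z,\alpha'z)\in\cI_0$. On the other hand, by $\Spin(7)$-invariance,
$$
\partial_s\partial_t\big|_{s=t=0}P(e^{s\alpha+t\alpha'}z)=P''(z)(\alpha z,\alpha'z)+P'(z)\,\Omega z\in\cI_0 .
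$$
Subtracting, we see that $\cI_0$ is preserved by the vector field $Y_\Omega(z):=\Omega z+\Gamma_z(\alpha z,\alpha'z)$. On each pair,
$$
Y_\Omega(u,w)=\big(\Omega u-\lan\Omega u,u\ran u,\;\;\Omega w-\lan\Omega u,u\ran w-2\lan\Omega u,w\ran u\big).
$$
This expression is linear in $\Omega$, so $Y_\Omega\,\cI_0\subset\cI_0$ for all $\Omega\in\mathrm{Sym}_0$.

\emph{Step 3: integration.} Let $z$ be the value of $\Psi$ at a point of $U$, in some frame. Since $|u^\nu|=1$ and $w^\nu\perp u^\nu$, the integral curve $z(t)$ of $Y_\Omega$ through $z$ is given by the projective action on the tangent bundle of $\sn^7$:
$$
u(t)=\frac{e^{t\Omega}u}{|e^{t\Omega}u|},\qquad
w(t)=\frac{e^{t\Omega}w-\lan e^{t\Omega}w,u(t)\ran u(t)}{|e^{t\Omega}u|}.
$$
The function $P_\Omega(z(t))$ is real-analytic. By \eqref{eq:P} and Step 2, all its derivatives vanish at $t=0$, so it is identically zero. A direct computation gives
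$$
2P_\Omega(z(t))=\frac{d}{dt}R(e^{2t\Omega}),\qquad\text{where}\quad R(G):=\sum_\nu\frac{\lan Gu^\nu,w^\nu\ran}{\lan Gu^\nu,u^\nu\ran}.
$$
Since $R(\mathrm{id})=0$ and $R$ is scale-invariant, $R$ vanishes on all positive definite matrices. It is thus zero as a rational function of the symmetric matrix $G$.

If the lines $\R u^\nu$ are distinct, the denominators are pairwise non-proportional linear forms in $G$. By unique factorisation, each divides its own numerator: $\lan Gu^\nu,w^\nu\ran=c_\nu\lan Gu^\nu,u^\nu\ran$ for all $G$. Taking $G=\mathrm{id}$ gives $c_\nu=0$, and then $G=u^\nu\otimes w^\nu+w^\nu\otimes u^\nu$ gives $w^\nu=0$.
\end{proof}

\begin{corollary}\label{cor:trans}
Let $g$ be free, and let $u^1,\dots,u^m$ define distinct harmonic $\rG_2$-structures on the complement $U$ of a finite set. If $w^\nu$ are Jacobi fields along $u^\nu$, and
$$
\sum_\nu\int_U\Big\lan\frac{d}{dt}\Big|_{t=0}\tau_{e^{2tf}g}(u^\nu),w^\nu\Big\ran=0\qquad\text{for all }f\in C_c^\infty(U),
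$$
then all the $w^\nu$ vanish.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:conf}, $\sum_\nu B(u^\nu,w^\nu)=0$. On a ball in $U$ we may identify the spin structures. There $V=u^\mu\pm u^\nu$ satisfies $|\Delta V|\leq C(|V|+|\nabla V|)$ locally. By unique continuation \cite{Aro}, two of the structures which agreed on an open set would agree on the connected set $U$. So the lines $\R u^\nu$ are distinct on a dense set, and Proposition \ref{prop:indep} applies.
\end{proof}

\section{Counting singular points}\label{sec:count}

\subsection{A criterion for codimension}

The spaces $H^2_\delta$ with $\delta<0$ contain unbounded sections, so we do not apply the implicit function theorem in them. Instead we estimate differences of solutions and use the following lemma.

\begin{lemma}\label{lem:crit}
Let $Z\subset\cM\times\R^\kappa$ have bounded projection to $\R^\kappa$. Let $K$ be a finite-dimensional normed space of smooth symmetric $2$-tensors, with $\dim K>d+\kappa$. Suppose that
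\begin{equation}\label{eq:lip}
\|k\|\leq C\big(\|g'-g''-k\|_{C^4}+|y'-y''|\big)\qquad\text{for all }(g',y'),(g'',y'')\in Z,\ k\in K .
\end{equation}
Then the projection of $Z$ to $\cM$ has codimension greater than $d$.
\end{lemma}

\begin{proof}
We may replace $Z$ by its closure. Its projection is then closed, so the families which miss it form an open set. Given a family $(g_s)$, consider the triples $(s,y,k)$ with $(g_s+k,y)\in Z$. For two such triples, \eqref{eq:lip} gives $\|k'-k''\|\leq C(|s'-s''|+|y'-y''|)$. The tensors $k$ which occur thus form a Lipschitz image of a subset of $\R^{d+\kappa}$, which has measure zero in $K$. Hence the open set is dense.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}

\emph{Step 1: countably many separable spaces.} Let $q$ be a tuple of $l$ distinct points of $M$. Using vector fields supported near these points, choose a smooth family of diffeomorphisms $\Phi_a$, for $a$ in a ball of $\R^{7l}$, such that the tuples $\Phi_a(q)$ fill a neighbourhood of $q$. Countably many such neighbourhoods cover all tuples of distinct points.

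For a given spin structure, let $\cC_q$ be the space of $C^2$ spinors on $M\setminus q$ with the following property. In fixed coordinates and frames at each point of $q$, the spinor differs from a $0$-homogeneous $C^2$ map by a term $V$ with $r^j|\nabla^jV|\to0$ for $j\leq2$. With the norm $\sup\sum_{j\leq2}r^j|\nabla^ju|$, this is a separable Banach space. Multiplication by its elements is bounded on $H^2_\delta$, and $\cC_q\subset H^2_\delta$ for $\delta<0$. By Lemma \ref{lem:tangent}, $\cC_q$ contains every conical harmonic unit spinor with singular set $q$, for every metric.

Fix $m$, and for each $\nu=1,\dots,m$ a spin structure, a tuple $q^\nu$ of $l_\nu\geq1$ points, and a family $\Phi^\nu$ from our countable collection. Suppose that $l:=\sum_\nu l_\nu>d$. Writing $a=(a^\nu)\in\R^{7l}$ and $u=(u^\nu)\in\prod_\nu\cC_{q^\nu}$, put
$$
\Xi(g,a,u):=\big(\tau_{(\Phi^\nu_{a^\nu})^*g}(u^\nu)\big)_{\nu=1}^m .
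$$
Let $\cX$ be the set of zeros of $\Xi$, with $g\in\cM$, such that each $u^\nu$ is a unit spinor with singular set exactly $q^\nu$, and the push-forwards by $\Phi^\nu_{a^\nu}$ of the corresponding $\rG_2$-structures are distinct. This is a separable metrisable space. The metrics in Theorem \ref{thm:reg} are covered by the projections of countably many such spaces. By Proposition \ref{prop:free} and the Lindel\"of property, it is enough to prove the following.
\begin{quote}
Every $(g_0,a_0,u_0)\in\cX$ with $g_0$ free has a neighbourhood in $\cX$ whose projection to $\cM$ has codimension greater than $d$.
\end{quote}

\emph{Step 2: the linear problem.} Choose $\delta<0$ as in Lemma \ref{lem:index} for all the $u_0^\nu$, and set
$$
\mathbf X:=\R^{7l}\oplus\bigoplus_\nu H^2_\delta\big((u_0^\nu)^\perp\big),\qquad
\mathbf Y:=\bigoplus_\nu H^0_{\delta-2}\big((u_0^\nu)^\perp\big).
$$
Let $\cD_1$ be the derivative of $\Xi$ at $(g_0,a_0,u_0)$ with respect to $g$, and $\cD_2:\mathbf X\to\mathbf Y$ its derivative with respect to $(a,u)$. The derivatives in $g$ and $a$ take values in $\mathbf Y$, because they are $O(r^{-2})$ and $\tau_g(u)\perp u$ for every unit spinor $u$. By Lemma \ref{lem:index}, $\cD_2$ is Fredholm, of index at most $7l-8l=-l$.

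An element of $\mathbf Y^*$ which annihilates $\im\cD_2$ is a tuple of Jacobi fields, smooth off the singular points. Suppose that it also annihilates $\cD_1(fg_0)$ for all smooth $f$. Pushing forward by the isometries $\Phi^\nu_{a_0^\nu}$ and applying Corollary \ref{cor:trans}, we find that it is zero. Hence there is a finite-dimensional space $K$ of tensors $fg_0$ which $\cD_1$ maps isomorphically onto a complement of $\im\cD_2$. With $\kappa:=\dim\ker\cD_2$,
$$
\dim K\geq\kappa+l>\kappa+d .
$$
Choose a bounded linear map $\Pi:\mathbf X\to\R^\kappa$ which is injective on $\ker\cD_2$. Then $(k,x)\mapsto(\cD_1k+\cD_2x,\Pi x)$ is an isomorphism from $K\oplus\mathbf X$ to $\mathbf Y\oplus\R^\kappa$, so
\begin{equation}\label{eq:iso}
\|k\|+\|x\|\leq C\big(\|\cD_1k+\cD_2x\|+|\Pi x|\big).
\end{equation}

\emph{Step 3: differences of solutions.} The map $(g,a)\mapsto\Phi_a^*g$ is $C^1$ from $C^4$ metrics to $C^2$ metrics. Moreover, $\tau_g(u)$ is a polynomial in $u$ and its derivatives, with at most two derivatives in total in each monomial, and with coefficients depending smoothly on the $2$-jet of $g$. Therefore $\Xi$ is $C^1$ on an open subset of $C^4\times\R^{7l}\times\prod\cC_{q^\nu}$, with values in $r^{-2}L^\infty\subset H^0_{\delta-2}$. Its derivative in $u$ has the form $\sum_{j\leq2}r^{j-2}c_j\nabla^j$, where the $c_j\in L^\infty$ depend continuously on $(g,a,u)$. So the full derivative of $\Xi$ also depends continuously on $(g,a,u)$ as an operator
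$$
C^4\oplus\R^{7l}\oplus H^2_\delta\longrightarrow H^0_{\delta-2}.
$$

Let $(g',a',u')$ and $(g'',a'',u'')$ lie in a small neighbourhood $\cN\subset\cX$ of the base point, and let $(h,b,V)$ be their difference. Integrating the derivative of $\Xi$ along the segment between them gives
$$
\|D\Xi_{(g_0,a_0,u_0)}(h,b,V)\|_{H^0_{\delta-2}}\leq o(1)\big(\|h\|_{C^4}+|b|+\|V\|_{H^2_\delta}\big),
$$
where $o(1)\to0$ as $\cN$ shrinks. Denote by $\perp$ the projection onto $u_0^\perp$, in each component. Since $u'$ and $u''$ are unit spinors,
$$
V-V^\perp=\big\lan V,u_0-\tfrac12(u'+u'')\big\ran u_0,
$$
which has norm $o(1)\|V\|$ in $H^2_\delta$. Thus $x:=(b,V^\perp)\in\mathbf X$ satisfies $\|\cD_1h+\cD_2x\|\leq o(1)(\|h\|_{C^4}+\|x\|)$. For any $k\in K$, write $h=k+(h-k)$ and apply \eqref{eq:iso}. If $\cN$ is small enough, the $o(1)$ terms are absorbed, and
$$
\|k\|\leq C\big(\|h-k\|_{C^4}+|\Pi x|\big).
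$$
This is \eqref{eq:lip} for the set $Z:=\{(g,\Pi(a,u^\perp))\mid(g,a,u)\in\cN\}$, whose projection to $\R^\kappa$ is bounded. Lemma \ref{lem:crit} completes the proof of Theorem \ref{thm:reg}, and with it that of Theorem \ref{thm:main}. \qed

\subsection{Nondegeneracy and the isometric flow}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $u_0$ be a smooth harmonic unit spinor for a free metric $g_0$. Write nearby unit spinors as $u=(u_0+V)/|u_0+V|$, with $V\in C^{2,1/2}(u_0^\perp)$, and let $\Xi(g,V)\in C^{0,1/2}(u_0^\perp)$ be the projection of $\tau_g(u)$ onto $u_0^\perp$. For small $V$, the zeros of $\Xi$ are the harmonic spinors, and $\partial_V\Xi$ is Fredholm of index zero. By Corollary \ref{cor:trans} with $m=1$, there is a finite-dimensional space $K$ of smooth tensors such that $D\Xi$ is surjective on $K\oplus C^{2,1/2}$ at $(g_0,0)$, hence on an open neighbourhood $\cN'$. Let $\cN\subset\cN'$ be a closed neighbourhood on which $V$ is bounded.

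By Schauder estimates, the set of metrics with a degenerate solution in $\cN$ is closed. For any $g$, the pairs $(k,V)$ with $(g+k,V)\in\cN'$ and $\Xi(g+k,V)=0$ form a smooth manifold of dimension $\dim K$. The degenerate solutions are the critical points of its projection to $K$, so by Sard's theorem our closed set has empty interior. Countably many such $\cN$ cover all pairs $(g_0,u_0)$ with $g_0$ free. By Proposition \ref{prop:free}, all smooth harmonic structures are therefore nondegenerate for a residual set of metrics.

By Theorem \ref{thm:reg} with $d=0$, we may also assume that all conical solutions are smooth. They are then isolated points of a separable space, so they are countable, and there are infinitely many by Theorem \ref{thm:all}. This proves (i). Nondegenerate solutions persist under small changes of the metric, by the implicit function theorem, which gives the last assertion of the theorem.

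For (ii), the minimiser $\varphi_1$ of Theorem \ref{thm:all} is now smooth and nondegenerate, so its Jacobi operator $L$ has strictly negative spectrum. In the chart above, centred at $\varphi_1$, the flow is a semilinear parabolic equation
$$
\partial_tV=LV+O(|V|^2+|\nabla V|^2).
$$
The principle of linearised stability \cite[Theorem 5.1.1]{Henry}, applied in $L^p$ with $p$ large, gives long-time existence and exponential decay in $C^1$ for $C^2$-small initial data. Parabolic estimates give the same decay for all derivatives.
\end{proof}

\section*{Afterword: further developments}

\noindent\textbf{The exceptional metrics.}
A metric with no smooth harmonic $\rG_2$-structure would have infinitely many conical solutions, all of them singular. Theorem \ref{thm:reg} shows that this amounts to infinitely many independent conditions, but a perturbative argument cannot exclude it, and we know no example. The mere presence of infinitely many singular solutions is no obstruction: the round sphere carries both those of Example \ref{ex:sphere} and its nearly parallel structures, which are harmonic.

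\medskip
\noindent\textbf{Homotopy classes.}
Our construction takes place in $H^1$, which does not see the obstruction in $H^7(M;\pi_7(\sn^7))$ to a homotopy between two unit spinors. It would be interesting to know which homotopy classes of $\rG_2$-structures contain harmonic representatives for a generic metric.

\medskip
\noindent\textbf{$\Spin(7)$-structures.}
These are given by unit spinors in a bundle of rank $8$ over an $8$-manifold. There the singularity $x/|x|$ has a link of Morse index $8$, equal to the number of translations, so the count of \S\ref{sec:count} gives zero. This agrees with the fact that it is topologically stable. Smooth existence in that case will require a different idea.

\end{document}
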